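\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{times,amssymb,amsthm,amsmath,geometry,hyperref}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newenvironment{claimproof}{\begin{proof}\renewcommand{\qedsymbol}{$\square$ (claim)}}{\end{proof}}

\DeclareMathOperator{\dpr}{dp}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\newcommand{\UU}{\mathbb U}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\Qq}{\mathbb Q}
\newcommand{\CM}{\mathcal M}
\newcommand{\CS}{\mathcal S}
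\newcommand{\CB}{\mathcal B}
\newcommand{\sub}{\subseteq}
\newcommand{\nrm}{\trianglelefteq}

\title{Infinitesimal subgroups and the linearity of simple groups of finite dp-rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-abelian definably simple group of finite dp-rank $d$ is stable or embeds in $\GL_d(D)$ for a division ring $D$. In characteristic $0$ one can take $D$ to be a field. No ambient field, topology or differentiability is assumed. More generally, a group of finite dp-rank with no non-trivial abelian normal subgroup is a subdirect product of finitely many definable groups, each stable or linear in this sense. The proof constructs a substitute for the adjoint representation from the action of the group on its infinitesimal subgroups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

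We study infinitesimal subgroups in arbitrary groups of finite dp-rank, and use them to show that the unstable definably simple groups in this class are linear.

Halevi, Hasson and Peterzil \cite{HHPgroups,HHPinf} attach an infinitesimal subgroup $\nu(G)$ to every infinite group interpretable in a $V$-minimal, power bounded $T$-convex or $p$-adically closed field. The principal application of their construction is that a non-abelian definably simple group in these settings is definably linear, over the valued field or over the residue field \cite{HHPss}. The prototype of this result is the o-minimal theorem of Peterzil, Pillay and Starchenko \cite{PPS}. Gismatullin, Halupczok and Macpherson \cite{GHM} treat groups definable in Hensel minimal fields. In these works the representation comes from differentiating conjugation over a field, which is either given or supplied by the o-minimal trichotomy.

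Johnson's work on fields \cite{Johnson} shows that finite dp-rank is by itself enough to produce infinitesimals. This suggests that linearity, too, might follow from finite dp-rank and instability alone. Our main theorem confirms this. Call a non-trivial group \emph{prime} if no two non-trivial normal subgroups commute. Every non-abelian definably simple group is prime, because the centralizer of a conjugacy class is a definable normal subgroup.

\begin{introtheorem}\label{T:main}
Let $G$ be a prime group of finite dp-rank $d$, interpretable in an NIP structure $\CM$. Then at least one of the following holds.
\begin{enumerate}
\item $G$ is stable.
\item $G$ embeds in $\GL_d(F)$ for a field $F$ of characteristic $0$. Moreover, after finitely many elementary extensions and Shelah expansions of $\CM$, there are an interpretable field $K$ of characteristic $0$, a definable subgroup $G_1\le G$ containing $G(\CM)$, and a definable homomorphism $G_1\to\GL_{d^2}(K)$ which is injective on $G(\CM)$.
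\item $G$ embeds in $\GL_d(D)$ for a division ring $D$ of positive characteristic.
\end{enumerate}
\end{introtheorem}

The proof is completed in Section \ref{S:main}. The theorem applies to groups interpretable in any dp-minimal structure, and to any expansion of a group having finite dp-rank. The first alternative includes the simple groups of finite Morley rank, where linearity is part of the Cherlin--Zilber problem. The theorem shows that such a group is linear over a division ring as soon as it has an unstable expansion of finite dp-rank.

Our conclusion is weaker than those of \cite{PPS,HHPss} in two ways. The representation is not claimed to be definable in $\CM$ itself, and in positive characteristic we do not show that $D$ can be taken commutative.

The proof has three stages. In Section \ref{S:inf} we construct infinitesimal subgroups and show that conjugation acts faithfully on them. In Section \ref{S:ab} we find an abelian section with a long filtration on which the action is still faithful. This step plays the role of Gleason's commutator estimate in Hilbert's fifth problem. For an algebraic group over a valued field, the model for this section is a quotient of two congruence subgroups, which can be identified with a piece of the Lie algebra. In Section \ref{S:lin} we show that dp-rank, computed along the filtration, is a Sylvester rank function on the group ring. This yields the representation.

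Along the way we need to control normal subgroups that are not assumed to be definable. We obtain, among other things, the following.

\begin{introtheorem}\label{T:second}
Let $G$ be a group of finite dp-rank $d\ge1$, interpretable in an NIP structure.
\begin{enumerate}
\item If $G$ has no non-trivial abelian normal subgroup, then it is a subdirect product of finitely many definable quotients to which Theorem \ref{T:main} applies (Corollary \ref{C:semisimple}).
\item If $P$ is any normal subgroup with $G/P$ infinite and prime, for example infinite and simple, then $P$ is externally definable, and $G/P$ is stable or linear over a division ring (Corollary \ref{C:quotients}).
\end{enumerate}
\end{introtheorem}

\section{Background and preliminaries}

\subsection{Notation and conventions}
All structures have NIP, and \cite{Simon} is our general reference. We work in a sufficiently saturated model $\UU$. \emph{Definable} means definable in $\UU^{eq}$ with parameters, and \emph{small} means of size less than the degree of saturation.

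A family of subsets of a definable set is \emph{uniform} if its members are the traces of instances of one formula, with parameters in an elementary extension. Equivalently, on every finite set each member agrees with an instance over $\UU$ of that formula. Thus the directed unions and directed intersections of members of a uniform family again form a uniform family. By the Baldwin--Saxl lemma, any finite intersection from a uniform family of subgroups is an intersection of boundedly many members. Hence arbitrary intersections from such a family form a uniform family.

The Shelah expansion $\UU^{Sh}$, by all externally definable sets, eliminates quantifiers and has NIP \cite{Shelah}. To \emph{name} some externally definable sets means to replace $\UU$ by a sufficiently saturated elementary extension of $\UU^{Sh}$. Those sets then become definable. A subgroup given as the group generated by certain definable sets is reinterpreted as the group generated by the same sets in the new model.

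\textbf{Throughout, $G$ is a definable group of dp-rank at most $d$, where $1\le d<\omega$.} We write $H^\#=H\setminus\{1\}$ and $X_x=x^G\cup(x^{-1})^G\cup\{1\}$. The normal closure of $x$ is $N(x)=\bigcup_kX_x^k$, and $N_L(x)$ is the normal closure in $L$. A \emph{section} of $G$ is a quotient $N/Q$ of normal subgroups of $G$, not necessarily definable. A normal subgroup $P$ is \emph{prime} if $G/P$ is. A group is \emph{ICC} if all its non-trivial conjugacy classes are infinite. Infinite prime groups are ICC. Primeness is a first order property: it says that for all $x,y\ne1$, some conjugate of $y$ does not commute with $x$.

\begin{fact}\label{F:groups}
\begin{enumerate}
\item If $H\nrm G$ centralizes the sections $N/B$ and $B/Q$, then $H'$ centralizes $N/Q$.
\item $G$ has no infinite family of pairwise commuting non-abelian subgroups.
\item Suppose that $1\neq N\nrm G$ contains no non-trivial abelian normal subgroup of $G$. Then $N$ contains a \emph{primary} subgroup, that is, some $1\ne N_0\nrm G$ in which no two non-trivial normal subgroups of $G$ commute.
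\end{enumerate}
\end{fact}
\begin{proof}
(1) is the three subgroups lemma. A family as in (2) would give $xy\ne yx$ the independence property. If (3) failed, repeated splitting would contradict (2).
\end{proof}

\subsection{Patterns and ranks}
A \emph{pattern} of depth $n$ and size $K\le\omega$ in a set $X$ consists of points $x_\eta\in X$, for $\eta\in K^n$, and sets $D_{i,j}$, for $i<n$ and $j<K$. Each row $i$ must be of one of two kinds:
\[
\text{an \emph{equality row}: } x_\eta\in D_{i,j}\iff\eta(i)=j;\qquad
\text{an \emph{order row}: } x_\eta\in D_{i,j}\iff\eta(i)\le j .
\]
Taking differences turns an order row into an equality row. We say that $X$ \emph{has} patterns of a given form if one uniform family provides them in every finite size.

The dp-rank $\dpr(X)$ is the largest depth of the patterns that $X$ has. The op-dimension $\op(X)$ of Guingona and Hill \cite{GH} is defined in the same way, using order rows only. Thus $\op\le\dpr$. A definable set is finite exactly when its dp-rank is $0$, and \emph{stable} exactly when its op-dimension is $0$. By quantifier elimination in $\UU^{Sh}$, naming does not change either rank of a definable set.

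If a definable set has patterns of some form, then it has one indexed by $\Qq^n$, with uniformly definable sets, which is \emph{indiscernible}: the type of a tuple of its points and parameters depends only on the order of the indices in each row. By the product Ramsey theorem, the rank of a finite union is the maximum of the ranks. For the same reason there is an ultrafilter on $\omega^n$ whose members all contain arbitrarily large finite grids. We write $\lim_\eta$ for the limit along such an ultrafilter.

Neither rank increases under definable surjections. Both are sub-additive, and hence additive on products. For dp-rank this is \cite{KOU}. For op-dimension see \cite{GH}; we include a proof of the form we use.

\begin{fact}\label{F:subadd}
$\op(ab/A)\le\op(b/A)+\op(a/Ab)$.
\end{fact}
\begin{proof}
Say that a tuple \emph{cuts} a sequence $I=I^-+I^+$, with both halves indexed by $\Qq$, if some formula over that tuple holds on $I^-$ and fails on $I^+$. The op-dimension of a tuple over $A$ is the largest number of mutually $A$-indiscernible sequences that it can cut.

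Let $ab$ cut such sequences $I_1,\dots,I_n$. By Ramsey and compactness we may assume that the $2n$ halves are mutually indiscernible over $Aab$. Call $I_i$ \emph{seen} if it is not indiscernible over $AbI_{\ne i}$. The unseen sequences are mutually indiscernible over $Ab$, so there are at most $\op(a/Ab)$ of them. If $I_i$ is seen, then some formula over $Ab$ and finitely many terms of the sequences changes its truth value as one variable crosses the cut of $I_i$. Shrink the seen sequences around their cuts so as to avoid all these terms, and append those terms and the parameters from $A$ to each entry. Now $b$ cuts every seen sequence, so there are at most $\op(b/A)$ of them.
\end{proof}

\subsection{Adding a row}
Most of our rank arguments go through the next two lemmas.

\begin{lemma}\label{L:row}
Suppose that for every finite $K$ there are points $z_{\eta,j}\in X$, for $\eta\in K^n$ and $j<K$, with the following properties, all sets coming from one uniform family.
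\begin{enumerate}
\item For each $j$, the points $z_{\eta,j}$ form a pattern of a given form, with sets independent of $j$.
\item For $j<j'$, some set $E_{j,j'}$ contains all the $z_{\eta,j}$ and none of the $z_{\eta,j'}$, or conversely.
\end{enumerate}
Then subgrids of these points form arbitrarily large patterns with one more equality row, whose sets are Boolean combinations of at most two of the $E_{j,j'}$.
\end{lemma}
\begin{proof}
By the product Ramsey theorem and Ramsey's theorem, we may assume that whether $z_{\eta,l}\in E_{j,j'}$ depends only on the position of $l$ relative to $j,j'$. The answers for $l=j$ and $l=j'$ differ. So one of them, say the first, differs from the answer for $j<l<j'$. Fix $j'$ maximal. Up to complementation, the sets $E_{j,j'}$ form an equality row or an order row in the index $l<j'$.
\end{proof}

\begin{lemma}\label{L:fibre}
Let $\pi:Y\to Y'$ be a definable surjection. Let $\CB$ be a uniform family of subsets of $Y$ such that every finite subset of $Y$ lies in a member of $\CB$. Assume that $\dpr(Y)=\dpr(Y')<\omega$, or that $\op(Y)=\op(Y')<\omega$ and $\CB$ is upward directed. Fix an infinite pattern $(x_\eta)$ witnessing that rank of $Y'$. Then some member of $\CB$ contains some fibre $\pi^{-1}(x_\eta)$.
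\end{lemma}
\begin{proof}
Suppose not. On any finite grid, choose inductively $B_j\in\CB$ containing all points chosen so far, and then $z_{\eta,j}\in\pi^{-1}(x_\eta)\setminus B_j$. Lemma \ref{L:row}, with $E_{j,j'}=B_{j'}$, gives $\dpr(Y)>\dpr(Y')$. If $\CB$ is directed, we can take the $B_j$ increasing, and they give a new order row.
\end{proof}

\begin{corollary}\label{C:finite test}
Let $H_1\le H$ be definable groups with $\dpr(H)=\dpr(H/H_1)<\omega$, and let $\CB$ be a uniform family of subgroups of $H$. There is a finite $F\sub H$ such that every member of $\CB$ containing $F$ contains $H_1$.
\end{corollary}
\begin{proof}
Otherwise apply Lemma \ref{L:fibre} to the members that do not contain $H_1$.
\end{proof}

\section{Normal subgroups}

\subsection{External definability}
We begin with a variant of the familiar chain condition for groups of finite burden; compare \cite{CKS}.

\begin{lemma}\label{L:breadth}
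There is $k$ such that for all $x_0,\dots,x_d\in G$, some $x_i^G$ is covered by $k$ translates of $\prod_{j\ne i}X_{x_j}^2$.
\end{lemma}
\begin{proof}
By compactness it suffices to find a finite cover for each tuple. The set $\Pi_i=\prod_{j\ne i}X_{x_j}$ is symmetric and invariant under conjugation. If there is no finite cover for any $i$, choose $x_{i,l}\in x_i^G$, for $l<\omega$, with the sets $x_{i,l}\Pi_i$ pairwise disjoint. These sets and the points $\prod_ix_{i,\eta(i)}$ form a pattern of depth $d+1$.
\end{proof}

The argument for the next lemma is that of \cite{ABKKW} for dominating sets in tournaments.

\begin{lemma}\label{L:dominate}
Let $\varphi(x;y_1,\dots,y_e)$ be symmetric in the $y_i$. Suppose that among any $e+1$ elements of a definable set $X$, repetitions allowed, one satisfies $\varphi$ over the others. Then there is $k$ such that every non-empty finite $F\sub X$ is covered by $k$ sets $\varphi(X;\bar y)$ with $\bar y\in F^e$.
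\end{lemma}
\begin{proof}
Given a probability measure on $F$, sample $e+1$ points independently. By symmetry, some $\varphi(F;\bar y)$ has measure at least $1/(e+1)$. By the minimax theorem there is a probability measure on $F^e$ giving each $\varphi(x;F^e)$, $x\in F$, measure at least $1/(e+1)$. By NIP and the $\varepsilon$-net theorem \cite{HW}, a set of bounded size meets all of these sets.
\end{proof}

\begin{proposition}\label{P:external}
There is a formula $\theta$ such that, if $P\nrm G$ and $G/P$ is ICC, then every finite subset of $P$ lies in a subset of $P$ defined by an instance of $\theta$. In particular these $P$ form a uniform family. This holds in every model.
\end{proposition}
\begin{proof}
Let $\varphi(x;\bar y)$ say that $x^G$ is covered by $k$ translates of $\prod_jX_{y_j}^2$, as in Lemma \ref{L:breadth}. If $\bar y\sub P$ and $\varphi(x;\bar y)$ holds, then $x$ has a finite class modulo $P$, so $x\in P$. Now apply Lemma \ref{L:dominate}.
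\end{proof}

\subsection{Powers of conjugacy classes}

\begin{lemma}\label{L:approx}
There is $c$ such that, for every $x\in G$, countably many translates of $X_x^c$ cover $N(x)$.
\end{lemma}
\begin{proof}
Put $X=X_x$. It suffices to find $k$ and a finite $\Phi$ with $X^{k+1}\sub X^k\Phi$. Indeed, then $X^{k+j}\sub X^k\Phi^j$ for all $j$, and by compactness $k$ can be bounded independently of $x$.

Call an infinite pattern \emph{$r$-robust} if it lies in some power of $X$ and each $x_\eta X^r$ is contained in or disjoint from each $D_{i,j}$. The largest depth of an $r$-robust pattern does not increase with $r$. Fix $r\ge1$ from which it has a constant value $m$, and put $R=8r+1$. Take an $(R+r)$-robust pattern $(x_\eta)$ of depth $m$ in $X^K$, and put $L=2K+1$.

Let $\|z\|$ be the word length with respect to $X$, infinite outside $N(x)$. Define
\[
\rho(z)=\min(\|z\|,K+8rL+1),\qquad f(b)=\lim_\eta\rho(x_\eta b),\qquad
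\delta(y,y')=\max_{b\in G}|f(yb)-f(y'b)|.
\]
The function $\rho$ is definable, and $\delta$ is a right invariant pseudometric.

Suppose that $y_j\in X^R$, $j<\omega$, have pairwise distances greater than $8r$, witnessed by $b_{j,j'}$. By Ramsey's theorem we may assume that $f(y_lb_{j,j'})$ depends only on the position of $l$ relative to $j<j'$. It then takes at most five values. Between its values at $l=j$ and $l=j'$ there are two consecutive values $v<v'$ with $v'-v>2r$. Put
\[
E_{j,j'}=\{z:\rho(zb_{j,j'})\le v+r\},\qquad z_{\eta,l}=x_\eta y_l.
\]
For almost all $\eta$, the set $z_{\eta,l}X^r$ is contained in or disjoint from $E_{j,j'}$, and the outcome is different for $l=j$ and $l=j'$. Lemma \ref{L:row} and compactness give an $r$-robust pattern of depth $m+1$, a contradiction.

Hence $X^R\sub B\Phi$ for a finite $\Phi$, where $B=\{y:\delta(y,1)\le8r\}$. Since $X$ is invariant under conjugation, $X^{RL}\sub B^L\Phi^L$. For $y\in B^L$ we have $f(y)\le K+8rL$, and so $\|y\|\le2K+8rL=RL-1$. Thus $X^{RL}\sub X^{RL-1}\Phi^L$.
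\end{proof}

By compactness, a minimal normal subgroup of $G(\UU)$ remains minimal after naming. We need the same for large minimal normal subgroups of quotients that are not yet definable.

\begin{corollary}\label{C:persist}
Let $P\nrm G$ be externally definable, and let $C$ be a minimal normal subgroup of $G/P$ with $|C|>2^{\aleph_0}$. Then $C$ remains minimal normal after naming $P$.
\end{corollary}
\begin{proof}
Work in $G/P$ and fix $x\in C^\#$. It suffices to find $l$ with $x\in X_y^l$ for all $y\in C^\#$. Suppose that $y_l\in C^\#$ and $x\notin X_{y_l}^l$ for each $l$. For each $l$, countably many translates of $X_{y_l}^c$ cover $C$. Two distinct elements of $C$ lie in a common translate for every $l$, so there is $z\ne1$ in $\bigcap_lX_{y_l}^{2c}$. But $x\in X_z^m$ for some $m$, which is absurd when $l\ge2cm$.
\end{proof}

\subsection{Prime subgroups}
The next result says that conjugation cannot contract a prime subgroup. The idea is that automorphisms commuting with a contraction are determined by very little data, so that one tuple can encode arbitrarily many of them.

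\begin{proposition}\label{P:primes}
Let $L\nrm G$ be definable and let $P$ be a prime subgroup of $L$ of infinite index. Then distinct $G$-conjugates of $P$ are incomparable, and there are at most $d$ of them.
\end{proposition}
\begin{proof}
There are no $d+1$ pairwise incomparable primes $Q_i$ of infinite index in $L$. Otherwise, by primeness, we could choose $x_i\in\bigcap_{j\ne i}Q_j\setminus Q_i$, contradicting Lemma \ref{L:breadth} for $L$. So it suffices to rule out $P^g\subsetneq P$. Assume this holds, and name $P$ using Proposition \ref{P:external}.

Let $A$ be the group of $d!$-th powers in the definable abelian group $Z(C_G(g))$. For $a\in Z(C_G(g))$, two of $P,P^a,\dots,P^{a^d}$ are comparable, so $P$ is comparable with $P^{a^{d!}}$. Thus the $A$-conjugates of $P$ form a chain. Put $P_k=P^{g^k}$ and $P_\infty=\bigcap_kP_k$. After replacing $g$ by a power, we have $g\in A$ and $\dpr(P_0/P_1)=\dpr(P_0/P_3)$. Operations on tuples below are coordinatewise.

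\begin{claim}
There is a finite tuple $\bar x$ from $P_0$ such that, if $a\in A$ and $\bar x^a\equiv\bar x$ modulo $P_3P_3^a$, then $v^a\equiv v$ modulo $P_\infty$ for all $v\in L$.
\end{claim}
\begin{claimproof}
For $a\in A$ with $P_3^a\le P_2$, the subgroup $F_a=\{y\in P_0:y^a\in yP_2\}$ contains $P_3$. By Corollary \ref{C:finite test} there is $\bar x$ such that $\bar x\sub F_a$ implies $P_1\le F_a$. Enlarge it so that $\bar x\not\sub P_1$.

Let $a$ be as in the claim. If $P_2\le P_3^a$, then $P_0\le P_1^a$, whence $\bar x^a\sub P_1^a$, which is false. So $P_3^a\le P_2$, and therefore $P_1\le F_a$. For $v\in L$ and $y\in P_1$ we get
\[
y^v\equiv(y^v)^a=(y^a)^{v^a}\equiv y^{v^a}\pmod{P_2}.
\]
Thus $v^av^{-1}$ centralizes $P_1/P_2$, so it lies in the prime $P_2$. This holds for all $v$, and $a$ commutes with $g$. Conjugating by powers of $g$ gives $v^av^{-1}\in P_\infty$.
\end{claimproof}

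Call $\bar a\in A^m$ \emph{spaced} if $P^{a_{i+1}}\le P_3^{a_i}$ for all $i$, and put $z(\bar a)=\bar x^{a_1}\cdots\bar x^{a_m}$. Suppose that $z(\bar a)=z(\bar b)$, where both tuples are spaced and the $b_i$ are powers of $g$. We show by induction that $a_ib_i^{-1}$ acts trivially modulo $P_\infty$. Cancel the first $i-1$ factors modulo $P_\infty$. This gives $\bar x^{a_i}\equiv\bar x^{b_i}$ modulo $P_3^{a_i}P_3^{b_i}$, and the claim applies. In particular $P^{a_i}=P^{b_i}$.

For $K<\omega$ and $\eta\in K^m$, take $b_i=g^{3(iK+\eta(i))}$. The resulting points $z(\bar b)$ form a pattern of depth $m$ with respect to the uniformly definable sets
\[
D_{i,j}=\{z(\bar a):\bar a\text{ is spaced and }P^{a_i}=P_{3(iK+j)}\}.
\]
As $m$ is arbitrary, this contradicts $\dpr(L^{|\bar x|})<\omega$.
\end{proof}

\begin{proposition}\label{P:socle}
Let $C$ be a non-abelian minimal normal subgroup of $G$, and let $L\nrm G$ be definable with $C\le L$. Then $C$ is a direct product of finitely many non-abelian minimal normal subgroups of $L$, permuted transitively by $G$.
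\end{proposition}
\begin{proof}
We first show that $C$ contains no abelian $1\ne A\nrm L$. If it did, the $G$-conjugates of $A$ would generate $C$. Then $C$ is perfect and locally nilpotent, so it has no proper subgroup of finite index. Take $a_i\in A^{g_i}$ and $c_i\in C$ for $i\le d$. By Lemma \ref{L:breadth}, some $a_i$ has a finite $L$-class modulo $B=\prod_{j\ne i}A^{g_j}$, so $[a_i,C]\sub B$. All the $[a_j,c_j]$ therefore lie in $B$, which is nilpotent of class at most $d$ by Fitting's theorem. Elements of this form generate $C'=C$. Hence $C$ is nilpotent, a contradiction.

Let $N_0\le C$ be a primary subgroup of $L$. If $N_0$ contains a minimal normal subgroup of $L$, then the conjugates of that subgroup commute and generate $C$, and we finish by Fact \ref{F:groups}(2). Assume that it does not. Then $N_0$ is infinite, and its non-trivial $L$-normal subgroups form a directed family with trivial intersection.

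Fix $x_0\in N_0^\#$ and a countably infinite $\Delta\le N_0$ such that $[N_L(y),N_L(z)]$ meets $\Delta^\#$ for all $y,z\in\Delta^\#$. Every non-trivial $L$-normal subgroup of $N_0$ contains a non-trivial element of the definable set $\{[e,x_0]:e\in L\}\sub N_0$. By compactness there is $x\in N_0^\#$ with $N_L(x)\cap\Delta=1$.

Let $P\nrm L$ be maximal with $x\in P$ and $P\cap\Delta=1$. It is prime, of infinite index. By Proposition \ref{P:primes} it has finitely many conjugates, and their intersection meets $C$ trivially. As $N_0$ is primary, some conjugate $P^g$ meets $N_0$ trivially. Then $[P^g,N_0]=1$, so $P^g\le P$. The inclusion is strict because $x\notin P^g$. This contradicts Proposition \ref{P:primes}.
\end{proof}

\section{Infinitesimal subgroups}\label{S:inf}

In this section $C=N(x)$ is a minimal normal subgroup of $G$, possibly abelian. Put $n=\max_k\op(X_x^k)$, and call $C$ \emph{stable} if $n=0$.

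\begin{lemma}\label{L:stable}
If $C$ is stable, then so is the definable group $G/C_G(C)$.
\end{lemma}
\begin{proof}
The sets $X_x\cap C_G(C_G(F))$, for finite $F\sub X_x$, form a uniform directed family covering $X_x$. By stability one of them is $X_x$. For this $F$ we have $C_G(F)=C_G(C)$, so $G/C_G(C)$ injects definably into a power of $X_x$.
\end{proof}

\subsection{The construction}
Assume from now on that $n\ge1$. Borrowing a term from \cite{Johnson}, we call $X\sub C$ \emph{heavy} if $\op(X)\ge n$. Heavy sets take the place of the critical sets of \cite{HHPinf}. The next lemma adapts the argument used there to intersect translates of critical sets.

\begin{lemma}\label{L:intersect}
If $X\sub C^m$ and $Y\sub C$ are definable and $Y$ is heavy, then $\op(X\cap g(Y\times\dots\times Y))=\op(X)$ for some $g\in C^m$. The same holds for right translates.
\end{lemma}
\begin{proof}
The map $(x,y)\mapsto xy^{-1}$ has a domain of op-dimension $\op(X)+mn$ and an image of op-dimension at most $mn$. By Fact \ref{F:subadd}, some fibre has op-dimension at least $\op(X)$.
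\end{proof}

\begin{proposition}\label{P:subgroup}
There is a heavy externally definable subgroup $S\lneq C$ contained in a definable subset of $C$.
\end{proposition}
\begin{proof}
Splitting an order row gives disjoint heavy definable sets $X_0,X_1\sub C$. Choose $g\in C$ with $X=X_0\cap X_1g$ heavy. Then $g^{-1}\notin X^{-1}X$, so it suffices to find $S\sub X^{-1}X$. Take an indiscernible pattern $(x_\eta,D_{i,j})$ in $X$ with $n$ order rows and as many further equality rows as possible.

\begin{claim}
After passing to an infinite subpattern, there is a heavy set $Y$ such that, for all $y\in Y$, the points $x_\eta y$ form a pattern in $X$ with the same sets $D_{i,j}$.
\end{claim}
\begin{claimproof}
A \emph{test} is a triple $(\eta,i,j)$, where $j\ne\eta(i)$ if $i$ is an order row. Its \emph{kind} is $i$ together with the position of $j$ relative to $\eta(i)$. It lies in \emph{block} $k$ if $j$ and all coordinates of $\eta$ lie in $(k,k+1)$. An element $y$ \emph{passes} it if $x_\eta y\in X$ and $x_\eta y\in D_{i,j}\Leftrightarrow x_\eta\in D_{i,j}$.

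For each $k<K$ choose one test of each kind in block $k$, so that in each order row all the indices used are distinct. Let $x_1,\dots,x_s$ be the points of these tests. Let $A$ consist of parameters for $G$, for $X$ and for the sets of these tests. Moving the order coordinates in small disjoint intervals shows that $\op(x_1\dots x_s/A)\ge sn$. The tuple $\bar g=(x_lx_1^{-1})_{l\ge2}$ has op-dimension at most $(s-1)n$, so $\op(x_1/A\bar g)\ge n$. If $x'\equiv_{A\bar g}x_1$, then $y=x_1^{-1}x'$ satisfies $x_ly\equiv_Ax_l$ for all $l$. So the set of $y$ passing all chosen tests is heavy.

Tests of one kind, one from each block, give an indiscernible sequence. If $y$ passes the chosen tests but fails some test in every block, we get such a sequence with many alternations. By NIP this is impossible for large $K$. So each $y$ in our heavy set passes all tests in some block, and one block works for a heavy set of $y$.
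\end{claimproof}

Let $F=\{b\in G:x_\eta b\in X\text{ for almost all }\eta\}$ and $S=\{s\in G:sF=F\}$. Both are definable in $\UU^{Sh}$. Since $1\in F$, we have $S\sub F\sub X^{-1}X$.

Suppose that $y_j\in Y$, $j<\omega$, give distinct sets $y_j^{-1}F$. Choose $b_{j,j'}$ in the symmetric difference of the $j$-th and the $j'$-th. Apply Lemma \ref{L:row} to the points $x_\eta y_j$ and the sets $Xb_{j,j'}^{-1}$. This adds a row to our pattern inside $X$, a contradiction. So finitely many cosets of $S$ cover $Y$, and $S$ is heavy.
\end{proof}

\begin{definition}\label{D:basis}
Name $S$, and let $\CS$ be the family of finite intersections of conjugates of $S$. For a small model $M$, the \emph{infinitesimal subgroup over $M$} is $\nu_M=\bigcap_{g\in G(M)}S^g$.
\end{definition}

By Lemma \ref{L:intersect}, the members of $\CS$ are heavy, hence non-trivial. By minimality of $C$, their intersection is trivial. By Baldwin--Saxl, $\CS$ is a definable directed family. So by saturation, \textbf{the intersection of any small subfamily of $\CS$ contains a member of $\CS$}.

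\subsection{Equicontinuity}
Call $E\sub G$ \emph{equicontinuous} if for every $S_1\in\CS$ there is $S_2\in\CS$ with $S_2^g\le S_1$ for all $g\in E\cup E^{-1}$. Finite unions, products and conjugates of equicontinuous sets are equicontinuous.

\begin{proposition}\label{P:not equi}
If $C$ is non-abelian, then it is not generated by an equicontinuous set.
\end{proposition}
\begin{proof}
Otherwise $C$ is a countable union of equicontinuous sets, so $S_0=\bigcap_{c\in C}S^c$ contains a member of $\CS$. Name $S_0$. The intersection $L$ of the normalizers of its conjugates is a definable normal subgroup containing $C$. By Proposition \ref{P:socle}, $C$ contains only finitely many normal subgroups of $L$. So $S_0$ has finitely many conjugates. Their intersection contains a member of $\CS$, and is therefore $C$. This contradicts $S\ne C$.
\end{proof}

\subsection{The action on the infinitesimals is faithful}

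\begin{proposition}\label{P:faithful}
If $G$ is prime, then no element of $G^\#$ centralizes a member of $\CS$.
\end{proposition}
\begin{proof}
The elements centralizing a member of $\CS$ form a definable normal subgroup $\Omega$. Assume that $\Omega\ne1$, so $C\le\Omega$. Write $C=C_1\times\dots\times C_k$ as in Proposition \ref{P:socle}, with $L=\Omega$. Since $G$ permutes the factors transitively, every member of $\CS$ projects non-trivially to each factor.

For a small model $M$ containing the parameters, let $Z_M$ be the centralizer of $\Omega(M)$ in $C$. It contains a member of $\CS$, and projecting shows that $Z_M\cap C_1\ne1$. Let $r(M)\le d$ be the largest op-dimension of an orbit $\bar h^\Omega$, for $\bar h$ a finite tuple from $Z_M$. This number does not increase as $M$ grows. Choose $M_0$ with $r=r(M_0)$ minimal, and $y\in Z_{M_0}\cap C_1^\#$. Then choose $M\supseteq M_0y$ with $|C_1(M)|>2^{\aleph_0}$, and an $m$-tuple $\bar h$ from $Z_M$ with $\op(\bar h^\Omega)=r$. Note that $\op((y,\bar h)^\Omega)=r$ as well.

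\begin{claim}
There are definable subgroups $L\nrm J\le\Omega$ such that $\Omega(M)\le L=C_J(\bar h)$ and $\op(\bar h^J)=r$.
\end{claim}
\begin{claimproof}
Choose $V\in\CS$ centralized by $\Omega(M)$ and by countably many elements that conjugate $\bar h$ to the points of a pattern witnessing $r$. For $H=C_\Omega(V)$ we have $\op(\bar h^H)=r$. Let $\bar V$ be the Cartesian power $V^m$. By Lemma \ref{L:intersect}, some left coset of $\bar V$ meets $\bar h^H$ in a set of op-dimension $r$. Conjugating by an element of $H$, we may take this coset to be $\bar h\bar V$. As $H$ centralizes $V$, the set $J=\{g\in H:\bar h^g\in\bar h\bar V\}$ is a subgroup, and $g\mapsto\bar h^{-1}\bar h^g$ is an anti-homomorphism on it. Let $L$ be its kernel.
\end{claimproof}

The group $C_1(M)$ is a non-abelian minimal normal subgroup of $\Omega(M)$, so $N_J(y)$ is perfect. Let $P\nrm J$ be maximal with $y\notin P$, and write $\tilde{\ }$ for images modulo $P$. The image $\tilde C$ of $N_J(y)$ lies in every non-trivial normal subgroup of $\tilde J$. It is non-abelian, lies in $\tilde L$, and contains a copy of $C_1(M)$. So $\tilde J$ is infinite and prime. By Proposition \ref{P:external} and Corollary \ref{C:persist}, we may name $P$, and $\tilde C$ stays minimal normal.

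The group $C_1(M)$ has trivial centre, but each of its finite subsets has a non-trivial centralizer in it. Thus $\tilde J$ has an infinite chain of centralizers and is unstable. By Lemma \ref{L:stable}, $\tilde C$ is unstable. Let $\tilde\CS$ be the family of Definition \ref{D:basis} for $\tilde C\nrm\tilde J$.

We claim that $\tilde y^L$ is equicontinuous. The projection $(y,\bar h)^J\to\bar h^J$ preserves op-dimension, and its fibre over $\bar h^g$ is $(y^L)^g\times\{\bar h^g\}$. If the claim fails, then one $S_1\in\tilde\CS$ witnesses the failure for all the countably many conjugates lying over the points of a fixed pattern. The sets
\[
\{(z,\bar h')\in(y,\bar h)^J:S_2^{\tilde z}\le S_1\text{ and }S_2^{\tilde z^{-1}}\le S_1\},\qquad S_2\in\tilde\CS,
\]
then contradict Lemma \ref{L:fibre}.

By Proposition \ref{P:socle} for $\tilde L\nrm\tilde J$, finitely many conjugates of $\tilde y^L$ generate $\tilde C$. This contradicts Proposition \ref{P:not equi}.
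\end{proof}

\section{Abelian sections}\label{S:ab}

In this section and the next, $G$ need not be prime. \textbf{We fix a small prime group $\Lambda\le G$ with $|\Lambda|>2^{2^{\aleph_0}}$.} It is not reinterpreted when we name sets.

\subsection{Scales and filtered modules}
Call a section of $G$ \emph{faithful} if no element of $\Lambda^\#$ centralizes it. If $H$ is a finite intersection of groups $N(\lambda)$ with $\lambda\in\Lambda^\#$, then $H'$ meets $\Lambda^\#$. By Fact \ref{F:groups}(1), an extension of an unfaithful section by an unfaithful section is therefore unfaithful. The group $\bigcap_{\lambda\in\Lambda^\#}N(\lambda)$ centralizes every unfaithful section, and lies in every normal subgroup of finite index.

For $Q\nrm G$, let $Q^*$ be the normal subgroup of all $x$ that commute modulo $Q$ with $\lambda^G$ for some $\lambda\in\Lambda^\#$.

\begin{lemma}\label{L:closure}
If $Q$ is a small union of definable sets, then $Q^{**}=Q^*$ and $G/Q^*$ is ICC.
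\end{lemma}
\begin{proof}
By compactness the centralizer $K_\lambda$ of $\lambda^G$ modulo $Q$ is a small union of definable sets, and $Q^*$ is the directed union of the $K_\lambda$. If $[x,\lambda^G]\sub Q^*$, then by compactness $[x,\lambda^G]\sub K_\mu$ for a single $\mu$. The sections $N(x)K_\mu/K_\mu$ and $K_\mu/Q$ are unfaithful, so $x\in Q^*$. An element with a finite class modulo $Q^*$ lies in $Q^{**}$, which gives the second assertion.
\end{proof}

\begin{definition}
\begin{enumerate}
\item A \emph{scale} is a sequence $(x_i)_{i<\omega}$ in $\bigcap_{\lambda\in\Lambda^\#}N(\lambda)$ with $x_i\notin N(x_j:j<i)^*$ for all $i$.
\item A \emph{filtered module} is a definable abelian section $A$ of $G$, with a descending chain $(A_\alpha)_{\alpha<|\Lambda|^+}$ of definable $\Lambda$-invariant subgroups such that $\Lambda$ acts faithfully on each $A_\alpha/A_{\alpha+1}$.
\item The \emph{length} of a section $N/Q$ is the supremum of the number of faithful factors in a finite chain of normal subgroups from $Q$ to $N$.
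\end{enumerate}
\end{definition}

Length is additive in extensions. Indeed, if $Q\le B\le N$ and a factor $N_1/N_0$ is faithful, then so is one of $N_1B/N_0B$ and $(N_1\cap B)/(N_0\cap B)$.

\begin{lemma}\label{L:long}
If the lengths of the abelian sections of $G$ have no finite bound, then after naming there is a filtered module.
\end{lemma}
\begin{proof}
We look for elements $y_\alpha$, $\alpha<|\Lambda|^+$. Put $B=N(y_\alpha:\alpha<|\Lambda|^+)$ and $Q_\alpha=N(y_\beta:\beta\ge\alpha)B'$. We require that for each $\alpha$ and each $\lambda\in\Lambda^\#$ there be $g_{\alpha,\lambda}$ with $[y_\alpha,\lambda^{g_{\alpha,\lambda}}]\notin Q_{\alpha+1}$.

This is a partial type. To realize a finite part of it, choose $\mu\in\Lambda^\#$ lying in $N(\lambda)$ for all the $\lambda$ that occur. Then choose the $y_\alpha$ in successive faithful factors of a long abelian section, so that they are moved by $\mu$.

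Take a realization. By Lemma \ref{L:closure} and Proposition \ref{P:external}, we may name $P=(B')^*$ and all the $Q_\alpha^*$. Then name the centre $A$ of the centralizer of $BP/P$ in $G/P$. It is an abelian normal subgroup containing $BP/P$. Since $y_\alpha\notin Q_{\alpha+1}^{**}$, the chain $A_\alpha=A\cap(Q_\alpha^*/P)$ is as required.
\end{proof}

\subsection{From a scale to a module}

\begin{proposition}\label{P:module}
If $G$ has a scale, then after finitely many namings it has a filtered module.
\end{proposition}
\begin{proof}
Assume not. Name the groups $U_i=N(x_j:j<i)^*$. Every finite subset of $U_i$ still lies in a $\theta$-definable subset of $U_i$, with $\theta$ as in Proposition \ref{P:external}. Put $T=N(x_i:i<\omega)$. It is contained in $\bigcup_iU_i$ and in $\bigcap_{\lambda\in\Lambda^\#}N(\lambda)$, and each $TU_i/U_i$ has infinite length.

By Lemma \ref{L:long}, abelian sections have length at most some $\ell\ge1$. So solvable sections have finite length. Hence the derived subgroup $W=T^{(3\ell+3)}$ is not contained in any $U_i$. Both $T$ and $W$ are countable unions of definable sets.

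For $H\in\{G,T,W\}$ and $i<j$, consider the largest dp-rank of the image in $G/U_i$ of a definable subset of $H\cap U_j$. By Ramsey's theorem we may pass to a subsequence of the $U_i$ on which these three numbers do not depend on $i<j$.

\begin{claim}\label{Cl:absorb}
Let $H\in\{G,T,W\}$ and let $K\sub H\cap U_j$ be definable, with $j\ge1$ and $1\in K$. Let $\CB$ be a uniform family of subsets of $G/U_0$ such that the image of each finite subset of $H$ lies in a member. Then some member contains the image of a translate $gK$. If the members are subgroups, one contains the image of $K$.
\end{claim}
\begin{claimproof}
Choose a definable $Y\sub H\cap U_{j+1}$ whose image modulo $U_j$ has maximal dp-rank. Apply Lemma \ref{L:fibre} to the map $YKU_0/U_0\to YU_j/U_j$.
\end{claimproof}

The claim remains true after further naming. Call a section $N/Q$ \emph{inner} if $U_0\le Q$ and $N\le TQ$.

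\begin{claim}\label{Cl:chief}
$T'$ centralizes every inner chief factor of $G$.
\end{claim}
\begin{claimproof}
Suppose that $t\in T'$ acts non-trivially on an inner chief factor $N/Q$. This factor is faithful, so it has more than $2^{\aleph_0}$ elements. Let $P\nrm G$ be maximal with $P\cap N=Q$. Then $C=NP/P$ lies in every non-trivial normal subgroup of $G/P$. Elements with finite classes form a normal subgroup centralized by $T$, so $G/P$ is ICC. Name $P$. By Corollary \ref{C:persist}, $C$ remains minimal normal. Choose $j\ge1$ with $t\in(T\cap U_j)'$ and $C\le U_jP/P$, and put $Z=C_G(C)$.

Suppose first that $C$ is stable. Then $G/Z$ is stable by Lemma \ref{L:stable}. The groups $U_iZ/Z$ form a uniform chain, by the property of $\theta$ above. So $U_iZ=U_{i+1}Z$ for some $i\ge j$, and the natural map
\[
U_{i+1}/U_0\longrightarrow U_{i+1}/U_i\times U_{i+1}Z/Z
\]
is onto. Comparing dp-ranks, we see that $U_{i+1}Z/Z$ is finite. Then $T$ centralizes it, so $t\in Z$, a contradiction.

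Thus $C$ is unstable. Let $\CS$ be the family of Definition \ref{D:basis} for $C\nrm G/P$. There are two cases.

\smallskip\noindent\textbf{Case 1: $C$ is non-abelian.} Given $S_1\in\CS$, apply Claim \ref{Cl:absorb} with $H=G$ and $K=U_j$ to the sets $\{g:S_2^g\le S_1\}$, $S_2\in\CS$. We obtain $S_2$ and $g$ with $(S_2^g)^u\le S_1$ for all $u\in U_j$. So $C$ is equicontinuous, contradicting Proposition \ref{P:not equi}.

\smallskip\noindent\textbf{Case 2: $C$ is abelian.} Let $\Omega\nrm G$ consist of the elements that centralize a member of $\CS$.

If $\Omega$ meets $\Lambda^\#$, then $T\le\Omega$. Apply Claim \ref{Cl:absorb} with $H=T$ and $K=X_t$ to the centralizers of the members of $\CS$. It follows that $N(t)$ centralizes a non-trivial subgroup of $C$, and hence all of $C$. This is a contradiction.

So $\Omega\cap\Lambda=1$. For $\alpha<|\Lambda|^+$, choose inductively $S_\alpha\in\CS$ contained in all the earlier $A_\beta$, and put $A_\alpha=\bigcap_{\lambda\in\Lambda}S_\alpha^\lambda$. Each $A_\alpha$ contains a member of $\CS$. We can therefore arrange that, for every $\lambda\in\Lambda^\#$, some element of $[A_\alpha,\lambda]$ lies outside $S_{\alpha+1}$. After naming, the $A_\alpha$ make the centre of $Z/P$ into a filtered module, contrary to our assumption.
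\end{claimproof}

Let $N/Q$ be an inner section of length at most $1$. Let $B/Q$ be the centralizer of $T$ in it, and put $B_1=[T,N]Q$. Every normal subgroup between $Q$ and $N$ is contained in $B$ or contains $B_1$. So $B_1/(B_1\cap B)$ is trivial or a chief factor. By Claim \ref{Cl:chief}, $T'$ centralizes the three factors of $Q\le B_1\cap B\le B_1\le N$.

An abelian section has a series with at most $\ell$ factors, each of length at most $1$. By Fact \ref{F:groups}(1), $T_1=T^{(3\ell+1)}$ centralizes every inner abelian section. In particular, modulo $U_0$, the group $T_1/T_1'''$ is nilpotent of class at most $3$, and hence metabelian. We conclude:
\begin{equation}\tag{$*$}
WU_0/U_0\text{ is non-trivial and perfect, and $W$ centralizes every inner abelian section.}
\end{equation}

For $U_0\le Q\nrm G$, let $Q^+/Q$ be the centralizer of $W$ in $G/Q$. By perfectness, $Q^{++}=Q^+$. Since $W$ lies in every normal subgroup of finite index, $G/Q^+$ is ICC. So the groups $Q^+$ form a uniform family. Fix $x\in W\setminus U_0^+$, and consider the normal subgroups $P\ge U_0$ with $P=P^+$ and $x\notin P$.

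Let $Q$ be the union of a chain $(P_\alpha)$ of these. We claim that $x\notin Q^+$. Otherwise each finite subset of $W$ commutes with $x$ modulo some $P_\alpha$. By Claim \ref{Cl:absorb} with $H=W$, so does $X_x$. Then $N(x)P_\alpha/P_\alpha$ is abelian, and $(*)$ gives $x\in P_\alpha^+=P_\alpha$, a contradiction.

By Zorn's lemma there is a maximal such $P$. Every normal $Q\supsetneq P$ has $x\in Q^+$, so it contains $[N(x),W]$. Hence $[N(x),W]P/P$ is an inner chief factor. Since $P=P^+$, it is not centralized by $W$. This contradicts Claim \ref{Cl:chief}.
\end{proof}

\section{Linearity}\label{S:lin}

Fix a filtered module $(A,A_\alpha)$, written additively with a left action.

\subsection{The rank function}
A \emph{Sylvester rank function} on a ring $R$ is, for us, a function $\rk$ from matrices over $R$ to $\mathbb N$ which vanishes on zero matrices and satisfies
\[
\rk(ab)\le\min(\rk a,\rk b),\qquad
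\rk\begin{pmatrix}a&c\\0&b\end{pmatrix}\ \ge\ \rk\begin{pmatrix}a&0\\0&b\end{pmatrix}=\rk a+\rk b .
\]
We do not require $\rk(1)=1$. We use the following theorem of Crawley-Boevey, which extends work of Schofield \cite[Chapter 7]{Schofield}.

\begin{fact}[{\cite[\S5]{CB}}]\label{F:CB}
For every Sylvester rank function on $R$ there are a ring $E$ and an $R$--$E$-bimodule $M$ such that, for every $p\times q$ matrix $a$, $\rk(a)$ is the $E$-length of $aM^q$.
\end{fact}

In the language of \cite{CB}, the function $R^p/aR^q\mapsto p\rk(1)-\rk(a)$ is a character. Every character is a finite sum of characters of modules of finite length over their endomorphism rings, and $M$ is the direct sum of these modules.

For a $p\times q$ matrix $a$ over $\Zz[\Lambda]$ and $\alpha<\beta$, put
\[
f_a(\alpha,\beta)=\dpr\big((aA_\alpha^q+A_\beta^p)/A_\beta^p\big),\qquad
\rk(a)=\min_\alpha\max_\beta f_a(\alpha,\beta).
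\]
The function $f_a$ is bounded, non-increasing in $\alpha$ and non-decreasing in $\beta$. There are only $|\Lambda|$ matrices. So, after passing to a cofinal subchain, \textbf{we may assume that $f_a(\alpha,\beta)=\rk(a)$ for all $a$ and all $\alpha<\beta$.}

\begin{proposition}\label{P:skew}
There are a division ring $D$, an integer $m\le d$, and a ring homomorphism $\rho:\Zz[\Lambda]\to M_m(D)$ with prime kernel, such that $\rho$ is injective on $\Lambda$ and $\rho(r)\ne0$ implies $\rk(r)>0$.
\end{proposition}
\begin{proof}
We check that $\rk$ is a Sylvester rank function. Only the inequality for triangular matrices is not immediate. Let $a$ and $b$ have $q$ and $q'$ columns. The triangular matrix sends $(u,v)\in A_0^q\times A_1^{q'}$ to $(au+cv,bv)$. Reduce the first entry modulo $A_1$ and the second modulo $A_2$. This kills $cv$, so the image is a product of dp-rank $f_a(0,1)+f_b(1,2)$, as required.

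Clearly $\rk(1)\le d$. For $\lambda\in\Lambda^\#$, the group $(\lambda-1)A_0$ meets every $A_i\setminus A_{i+1}$. So it is infinite modulo $A_\omega$, and $\rk(\lambda-1)>0$.

Thus $\Lambda$ acts faithfully on the bimodule $M$ of Fact \ref{F:CB}, which has $E$-length at most $d$. The subgroup acting trivially on all factors of a bimodule composition series is nilpotent and normal. Since $\Lambda$ is prime, it follows that $\Lambda$ acts faithfully on one factor $M_0$. As an $E$-module, the simple bimodule $M_0$ is a sum of $m\le d$ copies of one simple module. So $\End_E(M_0)\cong M_m(D)$. Let $\rho$ be the action on $M_0$. Its kernel is prime because $M_0$ is a simple bimodule.
\end{proof}

\begin{remark}
If $D$ has characteristic $p>0$, then $\rk(p)<\rk(1)$, so $A_0/(pA_0+A_1)$ is infinite. Thus positive characteristic occurs only if, after naming, some definable subgroup of $G$ has an infinite definable elementary abelian quotient.
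\end{remark}

\subsection{The case of characteristic $0$}
Assume that $D$ has characteristic $0$. We first embed $\Lambda$ in a prime ring of bounded dp-rank. If a ring $R$ is generated by a homomorphic image of a definable group $G_1$, its \emph{pieces} are the sets $R_l$ of sums of at most $l$ elements $\pm g$, with $g\in G_1$.

\begin{lemma}\label{L:ring}
After naming, there are a definable group $G_1$ with $\Lambda\le G_1\le G$, and a prime quotient $R$ of $\Zz[G_1]$ of characteristic $0$, such that $\Lambda$ injects into $R$ and all pieces of $R$ are definable of dp-rank at most $d^2$.
\end{lemma}
\begin{proof}
Choose an integer $k_0\ge1$ with $\rk(k_0)$ minimal, so that $\rk(kk_0)=\rk(k_0)$ for all $k\ge1$. For $\alpha\le\omega_1$, let $B_\alpha$ be the image of $k_0A_\alpha$ in $A/A_{\omega_1+1}$. Let $B_0[k]$ be the $k$-torsion of $B_0$. The map $z\mapsto(z+B_{\omega_1},kz)$ sends $B_0[k]+B_{\omega_1}$ onto
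\[
(B_0[k]+B_{\omega_1})/B_{\omega_1}\times kB_{\omega_1}.
\]
Since $\dpr(kB_{\omega_1})=\dpr(B_0)$, the first factor is finite. So the torsion of $B_0$ is countable modulo $B_{\omega_1}$. Hence, for some countable $\alpha$, all the torsion of $B_\alpha$ lies in $B_{\alpha+2}$.

Put $V_i=B_{\alpha+i}$ for $i\le2$. Then $\dpr(V_0/V_2)=\dpr(V_0/V_1)=\rk(k_0)$. Let $G_1$ be the common stabilizer of $A_\alpha$, $A_{\alpha+1}$, $A_{\alpha+2}$ and $A_{\omega_1+1}$.

\begin{claim}
There is $\bar v\in V_0^d$ such that every $r\in\Zz[G_1]$ with $r\bar v=0$ annihilates $V_1/V_2$.
\end{claim}
\begin{claimproof}
By saturation it suffices to treat those $r$ that lie in a given piece. Corollary \ref{C:finite test} gives a finite $F\sub V_0$ such that, for these $r$, $rF\sub V_2$ implies $rV_1\sub V_2$. Let $\bar v$ enumerate a minimal subset of $F$ whose image in $V_0\otimes\Qq$ has the same annihilator in $\Zz[G_1]$ as the image of $F$. If $r\bar v=0$, then $rF$ is torsion, so it lies in $V_2$.

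It remains to bound the length of $\bar v$. By minimality there are $r_i\in\Zz[G_1]$ such that $r_iv_j=0$ for $j\ne i$, while $r_iv_i$ has infinite order. The points $\sum_i\eta(i)v_i$ and the sets $\{z:r_iz=j\,r_iv_i\}$ form a pattern. So $|\bar v|\le d$.
\end{claimproof}

Let $\bar R$ be the image of $\Zz[G_1]$ in $\End(V_1/V_2)$. By the claim, each piece of $\bar R$ is a definable image of a subset of $V_0^d$, and so has dp-rank at most $d^2$.

If $r\in\Zz[\Lambda]$ and $\rho(r)\ne0$, then $\rk(k_0r)>0$. So $k_0rA_{\alpha+1}\not\sub A_{\alpha+2}$, and $r$ is non-zero in $\bar R$. Let $I$ be an ideal of $\bar R$ maximal among those avoiding all such $r$. As $\ker\rho$ is prime, so is $I$. Thus $R=\bar R/I$ is prime of characteristic $0$, and $\Lambda$ injects into it.

Finally we show that each $I\cap\bar R_l$ is externally definable. As in Lemma \ref{L:breadth}, among any $d^2+1$ elements $r_i\in\bar R_l$, some $G_1r_iG_1$ is covered by boundedly many translates of $\sum_{j\ne i}(G_1r_jG_1-G_1r_jG_1)$. If $G_1rG_1$ is finite modulo $I$, then $(\lambda-1)\bar Rr\sub I$ for some $\lambda\in\Lambda^\#$, so $r\in I$. Hence Lemma \ref{L:dominate} applies as in Proposition \ref{P:external}.

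Name these sets. Primeness is preserved, because it says that for all $r,s\in\bar R_l\setminus I$ there is $g\in G_1$ with $rgs\notin I$.
\end{proof}

\begin{lemma}\label{L:multiples}
There is a non-zero $a\in R$ such that $\Zz a$ is contained in a piece.
\end{lemma}
\begin{proof}
Work in a countable reduct in which the pieces of $R$ and their operations are definable, and over a countable model. Let $X$ be the image of $G_1$ in $R$. Put $e=d^2$, and let $\Sigma$ be the sum of $e+1$ copies of $X-X$. We show that $\Zz(a_0-a_1)\sub\Sigma-\Sigma$ for every indiscernible sequence $(a_t)_{t\in\Qq}$ in $X$.

Take $e+1$ disjoint open intervals, with indices $s_i<t_i<s_i'<t_i'$ in the $i$-th. For $\bar c\in\mathbb N^{e+1}$ put
\[
w_{\bar c}=\sum_{i\le e}\big(c_i(a_{s_i}-a_{t_i})+a_{s_i'}-a_{t_i'}\big).
\]
As $w_{\bar c}$ has dp-rank at most $e$, some interval $i$ is indiscernible over it. Taking $s''$ slightly less than $s_i'$, we get
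\[
w_{\bar c}+a_{s_i}-a_{t_i}\ \equiv\ w_{\bar c}+a_{s''}-a_{s_i'}\ \equiv\ w_{\bar c}.
\]
So we can always increase some $c_i$ by $1$ without changing the type of $w_{\bar c}$. Starting from $w_{\bar 0}\in\Sigma$, for each $k$ we reach some $w_{\bar c}\in\Sigma$ with some $c_i=k$. Moving $s_i$ slightly down to $s$ shows that $w_{\bar c}+k(a_s-a_{s_i})\in\Sigma$. Hence $k(a_0-a_1)\in\Sigma-\Sigma$.

Two distinct elements $\lambda,\mu\in\Lambda$ have the same type over our countable model. There is therefore $g$ such that both $\lambda,g$ and $\mu,g$ begin indiscernible sequences. Take $a=\lambda-\mu$.
\end{proof}

We recall some standard facts on prime rings, due to Martindale and to Posner and Rowen.

\begin{fact}[{\cite[Chapter 7]{Bresar}}]\label{F:Martindale}
Let $R$ be a prime ring with extended centroid $K$. Then $K$ is a field and the central closure $KR$ is a prime $K$-algebra.
\begin{enumerate}
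\item If $b_0,\dots,b_e\in R$ are $K$-linearly independent, there are maps $\tau_i(z)=\sum_ku_{ik}zv_{ik}$, with $u_{ik},v_{ik}\in R$, such that $\tau_i(b_j)=0$ exactly when $j\ne i$.
\item If $R$ satisfies a polynomial identity, then every non-zero ideal contains a non-zero central element, and $K$ is the fraction field of $Z(R)$.
\end{enumerate}
\end{fact}

\begin{proposition}\label{P:field}
The extended centroid $K$ of $R$ is a definable field, and there is a definable homomorphism $G_1\to\GL_{d^2}(K)$ which is injective on $\Lambda$. Moreover, $\Lambda$ embeds in $\GL_d(K^{\mathrm{alg}})$.
\end{proposition}
\begin{proof}
Let $a$ be as in Lemma \ref{L:multiples} and put $I=RaR$. For each $b\in I$, the group $\Zz b$ lies in a piece. Suppose that $b_0,\dots,b_{d^2}\in I$ are $K$-linearly independent. The points $\sum_i\eta(i)b_i$ and the sets $\{z:\tau_i(z)=j\,\tau_i(b_i)\}$ then form a pattern of depth $d^2+1$ in one piece, which is impossible. So $\dim_KKI\le d^2$.

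The prime algebra $KR$ acts faithfully on its ideal $KI$. Hence it is finite dimensional, so simple, and so equal to $KI$. A simple algebra of dimension at most $d^2$ has a faithful representation of dimension at most $d$ over $K^{\mathrm{alg}}$. This gives the last assertion.

By Fact \ref{F:Martindale}(2), $K$ is the fraction field of $Z(R)$, and $I$ contains a central element $z_0\ne0$. The centre meets each piece in a definable set, and one of these sets contains $\Zz z_0$. Let $X$ be such a set of maximal dp-rank; this rank is positive. For non-zero $z,z'\in Z(R)$, the map $(u,v)\mapsto uz+vz'$ cannot be injective on $X^2$. So every element of $K$ is a ratio of two elements of $X-X$, and $K$ is definable.

Choose a $K$-basis of $KR$ inside $R$. Clearing denominators shows that the matrix of left multiplication by $g$ is a definable function of $g\in G_1$.
\end{proof}

\section{The main theorem and its consequences}\label{S:main}

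\subsection{Existence of scales}
Let $G$ be infinite and prime. Let $\Lambda=G(M)$, where $M$ is a small model containing the relevant parameters and $|G(M)|>2^{2^{\aleph_0}}$.

\begin{lemma}\label{L:scale1}
If $G$ has no minimal normal subgroup, then it has a scale.
\end{lemma}
\begin{proof}
With $c$ as in Lemma \ref{L:approx}, it suffices to realize the partial type
\[
x_i\in X_\lambda^{2c},\qquad[x_i,\lambda^{g_{i,\lambda}}]\notin N(x_j:j<i)\qquad(i<\omega,\ \lambda\in\Lambda^\#).
\]
Restrict to $i\le k$ and to $\lambda$ in a finite set $F$. The non-trivial normal subgroups of $G$ are uncountable, and they form a directed family with trivial intersection. Put $E_{k+1}=\bigcap_{\lambda\in F}N(\lambda)$ and proceed downwards.

Given $E_{i+1}$, Lemma \ref{L:approx} and the pigeonhole principle provide $x_i\ne1$ in $E_{i+1}\cap\bigcap_{\lambda\in F}X_\lambda^{2c}$. By primeness, choose the $g_{i,\lambda}$ so that the displayed commutators are non-trivial. Let $E_i\le E_{i+1}$ be a non-trivial normal subgroup omitting them all.
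\end{proof}

\begin{lemma}\label{L:scale2}
If $G$ has an unstable minimal normal subgroup $C$, then after naming, some definable subgroup $H$ with $\Lambda\le H\le G$ has a scale.
\end{lemma}
\begin{proof}
Let $S$ and $\CS$ be as in Definition \ref{D:basis}, and fix $w\in C(M)^\#$. We first find $y_i,g_i\in G$, for $i<\omega$, such that, with $\Xi=\langle\Lambda,y_i:i<\omega\rangle$,
\[
[y_i,w]\notin S^{g_i}\qquad\text{and}\qquad y_j^\xi\in S^{g_i}\quad\text{for all }j<i\text{ and }\xi\in\Xi.
\]
By compactness it suffices to do this for $i\le k$. Put $M_{k+1}=M$ and proceed downwards. By Proposition \ref{P:faithful}, some $y_i\in\nu_{M_{i+1}}$ does not commute with $w$. Choose $g_i$ with $[y_i,w]\notin S^{g_i}$, and a small model $M_i$ containing $M_{i+1}$, $y_i$ and $g_i$. The group $\nu_{M_i}\le S^{g_i}$ is normalized by $G(M_i)$ and contains $y_j$ for all $j<i$. So it is normalized by $\Xi$, as required.

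Put $V_i=\bigcap_{\xi\in\Xi}S^{g_i\xi}$. This is the intersection of a small directed family $\mathcal V_i\sub\CS$. By saturation,
\[
\{g:V_i^g\le V_i\}=\bigcap_{S_1\in\mathcal V_i}\ \bigcup_{S_2\in\mathcal V_i}\{g:S_2^g\le S_1\}.
\]
The unions and the intersection are directed, so the normalizers of the $V_i$ form a uniform family. Their intersection $H$ is therefore externally definable, and it contains $\Xi$. Name $H$ and the $V_i$.

Now $Q_i=N_H(y_j:j<i)$ is contained in $V_i$, so $[y_i,w]\notin Q_i$. Since $C(M)$ is the unique minimal normal subgroup of $\Lambda$, the group $W=N_H(w)$ is perfect and lies in every $N_H(\lambda)$, $\lambda\in\Lambda^\#$. By Fact \ref{F:groups}(1), some $x_i\in[W,N_H(y_i)]$ is not centralized by $W$ modulo $Q_i$. These $x_i$ form a scale in $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We may assume that $G$ is infinite. Work in $\UU\succ\CM$, where $G$ is still prime, and take $M\supseteq\CM$. If $G$ has a stable minimal normal subgroup $C$, then $C_G(C)=1$, and $G$ is stable by Lemma \ref{L:stable}.

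Otherwise Lemma \ref{L:scale1} or Lemma \ref{L:scale2} gives a definable subgroup that contains $\Lambda=G(M)$ and has a scale. Proposition \ref{P:module} gives a filtered module, and Proposition \ref{P:skew} embeds $\Lambda$ in $\GL_d(D)$. If $D$ has positive characteristic, then (3) holds. If $D$ has characteristic $0$, then Proposition \ref{P:field} gives (2).
\end{proof}

\subsection{Semisimple groups and arbitrary quotients}
The next two results hold in any model.

\begin{corollary}\label{C:semisimple}
If $G$ has no non-trivial abelian normal subgroup, then there are finitely many definable prime subgroups $P_i$ with trivial intersection. Theorem \ref{T:main} applies to each $G/P_i$.
\end{corollary}
\begin{proof}
By Fact \ref{F:groups} there is a finite maximal family of pairwise commuting primary subgroups of the form $N(x_i)$. Let $P_i=C_G(x_i^G)$. By maximality, $\bigcap_iP_i=1$. Suppose that $N_1,N_2\nrm G$ are not contained in $P_i$. Then $[[N_1,N(x_i)],[N_2,N(x_i)]]$ is a non-trivial normal subgroup of $G$ inside $N(x_i)$, so it is not contained in $P_i$. It lies in $[N_1,N_2]$. Thus $P_i$ is prime.
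\end{proof}

\begin{corollary}\label{C:quotients}
Let $P$ be a prime subgroup of $G$ of infinite index, not assumed to be definable. Then $P$ is externally definable, and $G/P$ is stable or embeds in $\GL_d(D)$. Here $D$ is a field of characteristic $0$ or a division ring of positive characteristic.
\end{corollary}
\begin{proof}
By Proposition \ref{P:external}, $G/P$ is definable in the Shelah expansion, where it has dp-rank at most $d$. Apply Theorem \ref{T:main}.
\end{proof}

Our methods leave two questions open.

\begin{question}
\begin{enumerate}
\item Can the division ring in Theorem \ref{T:main}(3) always be taken commutative?
\item Does every unstable non-abelian definably simple group of finite dp-rank interpret an infinite field, without passing to Shelah expansions?
\end{enumerate}
\end{question}

\end{document}
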